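\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}
\newtheorem{Th}{Theorem}
\newtheorem{Prop}[Th]{Proposition}
\newtheorem{Lm}[Th]{Lemma}
\newtheorem{Co}[Th]{Corollary}
\newtheorem{Def}[Th]{Definition}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\area}{area}
\DeclareMathOperator{\id}{id}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}
\newcommand{\D}{\mathbb D}
\newcommand{\C}{\mathbb C}
\newcommand{\eps}{\varepsilon}

\begin{document}
\title{Non-computable Julia sets have small circuits.}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that every quadratic Julia set, Siegel and Cremer ones included, can be drawn by Boolean circuits of polynomial size, whether or not it is computable.
\end{abstract}

\section{Introduction.}
A program which draws the Julia set $J_c$ of $f_c(z)=z^2+c$ has two jobs. It must find out which set it has been asked to draw, by reading digits of $c$. It must then decide, for any given pixel of size $2^{-n}$, whether to paint it. Often both jobs are easy. Time polynomial in $n$ suffices for hyperbolic maps \cite{Br05,Ret}, parabolic maps \cite{Br06}, the Feigenbaum map \cite{DY16} and Collet--Eckmann maps \cite{DY18}.

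At other parameters things go badly wrong. Braverman and Yampolsky found Siegel Julia sets which no program can draw \cite{BY06}. Among the sets which can be drawn, there are Siegel \cite{BBY06}, Cremer \cite{DY19} and real \cite{RY} examples whose time complexity exceeds any prescribed bound. All these constructions exploit the discontinuity of $c\mapsto J_c$: a change of $c$ too small for the program to notice alters the picture. They show that the first job can be hard, and say nothing about the second. The screen has about $4^n$ pixels, and a general continuum takes about that many bits to describe. Thus we may ask:
\begin{itemize}
\item[(I)] Is there a quadratic Julia set whose pictures cannot be described with polynomially many bits?
\item[(II)] Is there one which stays hard to draw for a program that is handed, for each $n$, polynomially many bits of our choice?
\end{itemize}
Both answers are negative:

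\medskip\noindent
{\sl Every quadratic Julia set can be drawn in polynomial time with a polynomial amount of advice.}

\medskip\noindent
For Cremer sets this settles the non-uniform version of the two questions posed by Dudko and Yampolsky in \cite{DY19}. The hardest case is that of Siegel sets, which contains all the non-computable examples.

The paper is organized as follows. After recalling the definitions, we state the theorem in \S\ref{sec:result}. Our tools are collected in \S\ref{sec:tools}. In \S\S\ref{sec:level}--\ref{sec:list} we move small pieces of $J_c$ to a short list of positions. The pieces for which this fails lie along the boundary of a Siegel disk, and are treated in \S\ref{sec:siegel}. The circuits are assembled in \S\ref{sec:proof}.

\subsection{Siegel and Cremer quadratic Julia sets}
We use \cite{Mil} as a general reference. A cycle with multiplier $e^{2\pi i\theta}$, $\theta\notin\mathbb Q$, is called Siegel if the return map is linearizable near it, and Cremer otherwise. The maximal domains of linearization are the Siegel disks. A quadratic polynomial has at most one non-repelling cycle in $\C$.

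Let $\mathcal E$ be the set of $c$ for which $J_c$ is connected and $f_c$ has no attracting or parabolic cycle in $\C$. It contains all Siegel, Cremer and infinitely renormalizable parameters. Outside $\mathcal E$ the map is hyperbolic or parabolic. For $c\in\mathcal E$ we have $0\in J_c$, and by Sullivan's theorem every bounded Fatou component is mapped conformally onto a Siegel disk by some iterate.

\subsection{Preliminaries on circuits}
Let $S$ be a compact subset of a fixed square. A \emph{pixel function} of $S$ at resolution $n$ is a $\{0,1\}$-valued function on the points $z\in2^{-n-2}\mathbb Z^2$ of the square, equal to $1$ if $\dist(z,S)\le2^{-n-2}$ and to $0$ if $\dist(z,S)\ge2^{-n-1}$.

\begin{Def}
The set $S$ has circuits of size $P(n)$ if for every $n$ some Boolean circuit with at most $P(n)$ gates computes a pixel function of $S$ at resolution $n$ from the digits of $z$.
\end{Def}
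Polynomial size is equivalent to polynomial time with advice of polynomial length, which depends on $n$ but not on $z$. A poly-time machine with an oracle for $c$ yields such circuits. We describe circuits as algorithms which store polynomially many numbers, each with polynomially many digits. A holomorphic function on a disk, bounded on a twice larger disk, is stored as a Taylor polynomial.

\subsection{The main result}\label{sec:result}
\begin{Th}\label{ThMain}
Every quadratic Julia set has circuits of polynomial size. For $c\in\mathcal E$ the size is at most $Cn^C$, where $C$ is an absolute constant.
\end{Th}
In particular, each of the non-computable Julia sets of \cite{BY06} is poly-time computable relative to a suitable oracle.

\begin{Co}\label{CoMain}
Let $\mathcal J$ be the closure of $\{J_c:c\in\mathcal E\}$ in the Hausdorff metric. All sets in $\mathcal J$ have circuits of size $Cn^C$, and $\mathcal J$ is covered by $2^{Cn^C}$ balls of radius $2^{-n}$. No quadratic Julia set is NP-hard to draw, unless the polynomial hierarchy collapses.
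\end{Co}
The family $\mathcal J$ includes the limits of Cremer Julia sets under parabolic implosion which produce the lower bound of \cite{DY19}. We make no claim about the time needed to find the circuits, or about higher degrees.

The proof uses no a priori bounds, but borrows several ideas. Combining a distance estimator with stored long iterates goes back to \cite{Br06,DY16}. The area count in \S\ref{sec:level} is an averaged form of the argument by which Ye reproved Sullivan's theorem \cite{Ye}. In \S\ref{sec:siegel} we use the Wiman--Valiron method \cite{Hay}, and a quantitative form of Fatou's proof that a petal attracts a critical orbit.

\section{Hyperbolic metrics around the Julia set}\label{sec:tools}
From now on $c\in\mathcal E$, $f=f_c$, $J=J_c$ and $x_t=f^t(x)$. All constants, including those in $\lesssim$ and $\asymp$, are absolute. We write $D(x,r)$ for a Euclidean disk, and $NQ$ for the disk concentric with $Q$ and $N$ times larger. Hyperbolic metrics have curvature $-1$; $B(x,r)$ is a hyperbolic ball and $\|DF\|$ is the hyperbolic derivative.

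A \emph{window} is a pair $(x,s)\in\C\times(0,\infty)$. Its image under $f^t$ is $(x_t,s|Df^t(x)|)$. Two windows are \emph{$\Lambda$-close} if $\Lambda^{-1}\le s/s'\le\Lambda$ and $|x-x'|\le\Lambda\min(s,s')$. If $\psi$ is univalent on a simply connected domain with hyperbolic density $\rho$, then by the Koebe theorem the windows $(\psi(y),|\psi'(y)|/\rho(y))$ at two points at distance $d$ are $Ce^{Cd}$-close.

\begin{Lm}\label{LmS}
Let $F$ be a holomorphic map between simply connected hyperbolic domains.
\begin{itemize}
\item[(a)] If $\|DF(x)\|\ge\tanh d$, then $F$ maps $B(x,d)$ injectively over $B(F(x),\log\cosh d)$.
\item[(b)] If a branch $\psi$ of $F^{-1}$ with $\psi(F(x))=x$ is defined on $B(F(x),r)$, then $\|DF(x)\|\ge\tanh(r/2)$.
\item[(c)] If moreover $r\ge1$, $u$ is in the image of $\psi$ and $\tau=\|DF(u)\|$, then $d(x,u)\le r+2\log(1/\tau)+C$.
\item[(d)] Given $r$, if $\|DF(x)\|$ is close enough to $1$, then $F$ is injective and $\|DF\|^2\ge1/2$ on $B(x,r)$.
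\end{itemize}
\end{Lm}
\begin{proof}
Part (a) is Landau's theorem on bounded functions, (b) is the Schwarz lemma, and (d) follows from it by normality. For (c), by (a) there is an inverse branch on $B(F(u),\tau^2/C)$ with values in $B(u,1)$. It agrees with $\psi$ on the intersection of the two balls. This intersection contains a point whose distance from $F(x)$, in the hyperbolic metric of $B(F(x),r)$ itself, is at most $r+2\log(1/\tau)+C$. Now apply the Schwarz lemma to $\psi$.
\end{proof}

\begin{Lm}\label{LmC}
Let $Y$ be holomorphic in $\D$, with $|Y|\le1$ and $\max_{|z|\le1/2}|Y|\ge e^{-V}$, $V\ge2$. Let $0<\eta\le1/8$ and $P=(V/\eta)^C$. Then $Y$ has at most $P$ zeros in $|z|\le1-\eta$. If $|z|\le1-2\eta$ and $z$ is at distance at least $\varrho\in(0,1]$ from them, then $|Y'/Y|\le P/\varrho$ and $|Y|\ge(\varrho/3)^P$ at $z$.
\end{Lm}
\begin{proof}
Count the zeros by Jensen's formula. Divide by the corresponding Blaschke product of the disk $|z|<1-\eta$, and apply Harnack's inequality to the logarithm of the modulus of the quotient.
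\end{proof}

Let $G$ be the Green's function of the filled Julia set. Put $\omega=G/|\nabla G|$ where $G>0$, $\omega=0$ on $J$, and let $1/\omega$ be the hyperbolic density in each bounded Fatou component. Then
\begin{equation}\label{EqOmega}
\omega(f(z))=|f'(z)|\,\omega(z),\qquad\omega(z)\asymp\dist(z,J)\ \text{ on bounded sets}.
\end{equation}
The second relation is the usual distance estimate, a consequence of the Koebe theorem.

For $j\in\mathbb Z$ let $V_j=\{G<2^{-j}\}$. These are nested Jordan domains. Denote the hyperbolic density, distance and area of $V_j$ by $\rho_j=1/r_j$, $d_j$ and $\area_j$, and put $W_j(x)=(x,r_j(x))$. Recall that $r_j(x)\asymp\dist(x,\partial V_j)$.

\begin{Lm}\label{LmG}
If $j\ge0$ and $x\in V_{j+1}$, then $\omega(x)\lesssim r_j(x)$ and $r_{j-1}(x)\lesssim r_j(x)$. Moreover, $r_0(x)\asymp1$, and the infimum of $r_j(x)$ over such $j$ is $\asymp\omega(x)$.
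\end{Lm}
\begin{proof}
If $G(y)>0$, then by Harnack's inequality $G$ changes by a factor less than $2$ on a disk of radius $\asymp\omega(y)$ about $y$. On the other hand, it doubles along a gradient arc from $y$ of length $\lesssim\omega(y)$. The first fact gives $\omega(x)\lesssim r_j(x)$, which is obvious if $G(x)=0$. If $y\in\partial V_j$ is nearest to $x$, the two facts give $\dist(y,\partial V_{j-1})\lesssim\omega(y)\lesssim|x-y|$. The second fact bounds the infimum if $G(x)>0$. If $G(x)=0$, use that $\partial V_j\to J$.
\end{proof}

The \emph{level} $\lambda(j)=\log\rho_j(0)$ thus increases to infinity by bounded steps. In Riemann coordinates centered at $0$ and $c$, the map $f:V_j\to V_{j-1}$ is $\zeta\mapsto\zeta^2$. Hence
\[
\|Df(x)\|=\tanh d_j(x,0),\qquad d_{j-1}(f(x),c)\ge d_j(x,0)-\log2,\qquad r_{j-1}(c)=2r_j(0)^2,
\]
and $f$ is injective on every ball which misses $0$. Put $\delta_j(x)=-\log\tanh d_j(x,0)$. This decreases with $j$, and is $\asymp e^{-2d_j(x,0)}$ when $d_j(x,0)\ge1$. If $f$ is injective on $S\subset V_j$, then
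\begin{equation}\label{EqArea}
\area_j(S)-\area_{j-1}(f(S))=\mu_j(S),
\end{equation}
where $\mu_j$ is the measure with density $4(1+|\zeta|^2)^{-2}$, of total mass $2\pi$.

A \emph{trajectory} starting at index $j$ is an orbit $x_t$ regarded as lying in $V_{j-t}$. Its $t$-th step has \emph{index} $j-t$ and \emph{pass} $d_{j-t}(x_t,0)$. Its \emph{loss} over $T$ steps is $\sum_{t<T}\delta_{j-t}(x_t)=-\log\|Df^T(x)\|$.

\section{How close an orbit comes to the critical point}\label{sec:level}
Fix a large $A$. For a Fatou point $x$, let $T(x)\le\infty$ be the first time $T$ such that
\[
|x_T-x_t|<e^{-A}\max(\omega(x_t),\omega(x_T))\quad\text{for some }t<T.
\]
Such $x_t$ and $x_T$ lie in the same Fatou component. It is not the basin of infinity, by Harnack's inequality, so it is a Siegel disk. Let $\eps_0$ be a small constant and $R=5A$.

\begin{Prop}\label{PropLevel}
Let $i\ge0$, let $x\in V_{i+1}$ be a Fatou point with $\omega(x)\ge e^{-A}r_i(x)$, and let $\lambda(j)\ge\lambda(i)+CA^2$. Then all points $x_t\in V_{j+1}$ with $t<T(x)$ satisfy $d_j(x_t,0)>R$, and the sum of $\delta_j(x_t)$ over them is at most $\eps_0$.
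\end{Prop}
\begin{proof}
\emph{Step 1: distant passes.} Let $j\ge i$ and $T\le T(x)$. We claim that
\begin{equation}\label{EqFar}
\text{if }x_t\in V_{j+1}\text{ and }d_j(x_t,0)>R\text{ for all }t<T,\text{ then }\sum_{t<T}\delta_j(x_t)\le\eps_0.
\end{equation}
The numbers $\sigma_t=\omega(x_t)\rho_j(x_t)$ satisfy $\sigma_0\ge e^{-A}$ and $\sigma_{t+1}\ge e^{-\delta_j(x_t)}\sigma_t$. By induction on $T$ we may assume $\sigma_t\ge e^{-A-1}$ for $t<T$. The disks $D(x_t,e^{-A}\omega(x_t)/2)$ are disjoint, and contain balls of $V_j$ of radius $\asymp e^{-2A}$. So the sum is $\lesssim e^{4A}\int_{R-1}^\infty e^{-2d}\sinh d\,{\rm d}d\lesssim e^{-A}$, which proves \eqref{EqFar}.

For an integer $k>\lambda(i)$ let $j_k$ be the first index with $\lambda(j_k)\ge k$, so that $r_{j_k}(0)\asymp e^{-k}$. Let $T_k$ be the first $t<T(x)$ with $x_t\in V_{j_k+1}$ and $d_{j_k}(x_t,0)\le R$. By \eqref{EqFar} and monotonicity in $j$, it suffices to show that $T_k$ cannot exist for all $k\le\lambda(i)+CA^2$. Suppose that it does.

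\emph{Step 2: a ball moved almost isometrically.} The numbers $T_k$ and $m_k=T_k+j_k$ are nondecreasing, and $x\in V_{m_k+1}$. By Lemma~\ref{LmG}, $\log\rho_{m_k}(x)$ stays in an interval of length $A+O(1)$. Put $L=\lceil3R\rceil$. There is $k$ such that $\rho_m(x)\le e^{\eps_0}\rho_{m_k}(x)$, where $m=m_{k+5L}$. Let $S$ be the ball of $V_m$ about $x$ of area $60$, and let $S_t=f^t(S)$.

Suppose $k\le k'\le k+5L$, $T_k\le t\le T_{k'}$, $j\ge j_{k'}$ and $t+j\le m$. By \eqref{EqFar} for $j_{k'}$, the map $f^t:V_m\subset V_{t+j}\to V_j$ has derivative at least $e^{-2\eps_0}$ at $x$. By Lemma~\ref{LmS}(d),
\begin{equation}\label{EqIso}
f^t\text{ is injective on }S,\qquad\|Df^t\|^2\ge1/2\text{ on }S,\qquad\area_j(S_t)\ge30.
\end{equation}

\emph{Step 3: the ball returns quickly.} Choose $k'\in\{k,k+L\}$ to minimize $\Delta=j_{k'+L}-j_{k'}$. Put
\[
t_1=T_{k'+L},\qquad t_0=\max(T_{k'},t_1-2\Delta),\qquad\ell=t_1-t_0.
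\]
By the Koebe theorem, $S_{t_1}$ lies in a disk about $0$ of radius $\lesssim e^{2R-k'-L}$. So $\area_j(S_{t_1})\le1$ for $j\le j_{k'}$. In particular $\ell>0$, by \eqref{EqIso}.

Consider the $\ell$ indices $j\in(j_{k'}-\ell,j_{k'}]$. At least half of them satisfy $\area_{j+\ell}(S_{t_0})\ge30$. Indeed, \eqref{EqIso} applies to all of them if $t_0=T_{k'}$, and to those with $j+\ell\ge j_{k'+L}$ if $\ell=2\Delta$. Summing \eqref{EqArea}, we get
\[
14\ell\le\sum_j\big(\area_{j+\ell}(S_{t_0})-\area_j(S_{t_1})\big)=\sum_j\sum_{0\le t<\ell}\mu_{j+\ell-t}(S_{t_0+t}).
\]
At most $2\ell$ measures occur, each evaluated at distinct values of $t$. If the sets $S_{t_0+t}$ were disjoint, the right side would be at most $4\pi\ell<14\ell$. So two of them, at times differing by some $p\le2\Delta\le j_{k+2L}-j_k$, intersect.

\emph{Step 4: the contradiction.} Put $T=T_{k+5L}$ and $j=j_{k+5L}$. Iterating forward, we find $y\in S_{T-p}\cap S_T$. By \eqref{EqIso} and the chain rule, $f^p:V_{j+p}\to V_j$ has derivative at least $1/\sqrt2$ at $y$. Since $\rho_{j+p}\ge\rho_j$, and $y,f^p(y)\in S_T$ are at bounded distance in $V_j$, we get $|Df^p(y)|\gtrsim1$.

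On the other hand, $|y|$ and $|f^p(y)|$ are $\lesssim e^{2R-k-5L}$, and $f^p$ maps $V_{j_{k+2L}}$ into $V_{j_k}$. By the Schwarz lemma it maps a disk about $0$ of radius $\asymp e^{-k-2L}$ into one of radius $\asymp e^{-k}$. Since $Df^p(0)=0$, Cauchy's estimate gives $|Df^p(y)|\lesssim e^{2R-L}\le e^{-R}$. This is impossible for large $A$.
\end{proof}

\section{A short list of windows}\label{sec:list}
A window can be iterated with bounded distortion until its trajectory has accumulated a definite loss. If the loss is due to a close pass, the window arrives near $0$. It may instead be due to a great many distant passes, as happens near a parabolic point. We show that this too can happen in only a few places.

Let $C_1$ be a large constant and $R_*=C_1+2$. Define $\eta_*$ by $e^{-\eta_*}=\tanh(R_*+1)$. An \emph{epoch} is a maximal interval $I$ of indices $j\ge0$ on which $\lfloor\lambda(j)/\eta_*\rfloor$ is constant. Let $a=\min I$, and let $p=p(I)\le\infty$ be the least $t\ge1$ with $d_a(f^t(0),0)\le R_*$. By Lemma~\ref{LmS}(a), applied to the inclusion $V_j\to V_a$, for finite $p$ we have
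\begin{equation}\label{EqRet}
d_j(f^p(0),0)\le R_*+1\quad\text{for all }j\in I.
\end{equation}

\begin{Lm}\label{LmShort}
Suppose a trajectory makes $T\le p(I)$ steps with indices in $I$, and all its passes are at least $d\ge R_*$. Then the branch of $f^{-T}$ along it is defined on $B(x_T,d-C_1)$.
\end{Lm}
\begin{proof}
We use induction on $T$. Pull the ball back along the trajectory. If this fails, then its univalent pullback to some time $e+1$ contains $c$. The trajectory of $c$ from time $e+1$ to time $T$ has its passes at points $f^t(0)$ with $1\le t<p$, so they exceed $R_*$. By induction and Lemma~\ref{LmS}(b), its derivative is at least $\tanh1$. By Lemma~\ref{LmS}(c), the pass of $x_e$ is at most $d-C_1+C$. This is a contradiction if $C_1>C$.
\end{proof}

\begin{Prop}\label{PropThin}
There is $C_2$ such that for every large $K$ and every epoch $I$ there is a set $\mathcal L_I$ of at most $K^C$ windows with the following property. Let a trajectory start at index $j$ and make $T$ steps with indices in $I$. Suppose that
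\begin{itemize}
\item all its passes are at least $R_0=C_2\log K$;
\item its loss is at least $K^{-2}$;
\item $d_{j-T}(x_t,x_T)\ge e^{-K}$ for all $t<T$.
\end{itemize}
Then, for some $l\le T$, the window $W_{j-l}(x_l)$ is $K^C$-close to a window in $\mathcal L_I$.
\end{Prop}
\begin{proof}
\emph{Step 1: a return close to the identity.} By Lemmas~\ref{LmShort} and~\ref{LmS}(b), $T>p$, and the branch $\varphi$ of $f^{-p}$ along the last $p$ steps is defined on $B(x_T,R_0-C_1)$. Identify $V_{j-T}$ with $\D$ so that $x_T=0$. Then $\varphi$ takes values in $\D$. The function $Z=\varphi-\id$ satisfies $|Z|\le2$ and $|Z(0)|\gtrsim e^{-K}$.

Put $L=2\log K+C$. By Lemma~\ref{LmS}(b), the ball $B(0,L)$ cannot be pulled back to time $0$. Apply Lemma~\ref{LmC} in $B(0,L+3)$. We find a ball $U$ about $0$, of radius between $L$ and $L+1$, and a power $P$ of $K$ independent of $C_2$, such that
\begin{equation}\label{EqZ}
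|Z'/Z|\le P\quad\text{and}\quad|Z|\ge e^{-P}\quad\text{within Euclidean distance }1/P\text{ of }\partial U.
\end{equation}
Let $\psi_t:U\to V_{j-t}$ be the pullbacks of $U$, so that $\psi_{T-p}=\varphi$. For some $e<T-p$ and $w\in U$ we have $\psi_{e+1}(w)=c$. Put $u_t=f^{t-e}(0)$ for $t\ge e$.

Let $R_2\ge R_*+2$ be a constant to be fixed below. Let $l-1$ be the last time in $[e,T)$ at which the pass of $u_t$ is at most $R_2$. Since $\varphi$ is defined on a very large ball about $w$, the loss of $u_t$ over the last $p$ steps is very small. Thus $l\le T-p$. For $l\le t\le T$, all iterates up to time $T$ are injective on the ball $B(u_t,R_2)$ of $V_{j-t}$.

Put $u=u_l$, $\tau=\|Df^{T-l}(u)\|$ and $\beta=\tau(1-|w|^2)$. By Lemma~\ref{LmS}(c), the pass of $x_{l-1}$ is at most $L+2\log(1/\tau)+R_2+C$. So $\tau\le P^{-3}$ if $C_2$ is large. With constants independent of $R_2$, we have
\begin{equation}\label{EqBeta}
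f^{T-l}(B(u,1))\supset D(w,\beta/C_0),\qquad\dist(w,\partial U)\le\beta,\qquad|Z(w)|\le C_0\beta.
\end{equation}
The first statement is the Koebe theorem, and the second is the Schwarz lemma for $\psi_l$. For the third, \eqref{EqRet} gives $d_{j-l}(u,f^p(u))\le R_*+1$. The map $f^{T-p-l}$ sends these two points to $\varphi(w)$ and $w$. It is univalent on $B(u,R_2)$, with derivative at most $2\tau$ at $u$, so the Koebe theorem applies again.

\emph{Step 2: a chart.} Fix a small constant $\eps$. Put $\beta_1=C_0\beta/\eps$, $H=\eps/(2P\beta_1)$ and
\[
y(\zeta)=w-\beta_1\zeta w/|w|,\qquad\Psi=\psi_l\circ y.
\]
By \eqref{EqZ} and \eqref{EqBeta}, $1\le H\le e^{2P}$, and $\Psi$ is univalent on $\bigcup_{1\le t\le H}D(t,t/2)$. In the coordinate $\zeta$, the map $\varphi$ takes there the form $\zeta\mapsto\zeta+\xi(1+O(\eps))$, with a constant $0<|\xi|\le\eps$.

By the first statement in \eqref{EqBeta}, $\psi_l$ sends $w-\beta w/(2C_0|w|)$ into $B(u,1)$. Hence $\Psi(D(1,1/4))\subset B(u,R_3)$ for a constant $R_3$ independent of $R_2$. Fix $R_2=R_3+R_*+2$. For $y$ near $y(1)$, the points $f^p(\psi_l(\varphi(y)))$ and $\psi_l(y)$ both lie in $B(u_{l+p},R_2)$. Both are sent to $\varphi(y)$ by $f^{T-l-p}$, which is injective there. So they coincide, and by continuation this holds along the whole chart. The Koebe theorem now gives
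\begin{equation}\label{EqODE}
f^p(\Psi(\zeta))-\Psi(\zeta)=-\xi\,\Psi'(\zeta)(1+O(\eps))\quad\text{on }\bigcup_{1\le t\le H}D(t,t/8).
\end{equation}
The window $(\Psi(1),|\Psi'(1)|)$ is $C$-close to $W_{j-l}(u)$, and hence to $(c,r_a(0)^2)$. The points $y(H)$ and $0$ are at distance $O(\log K)$ in the hyperbolic metric of $U$, and $\|D\psi_l(0)\|\asymp1$ as a map from $\D$. Hence $(\Psi(H),H|\Psi'(H)|)$ is $K^C$-close to $W_{j-l}(x_l)$.

\emph{Step 3: there are few charts.} Sort all charts which arise from the epoch $I$ into $O(P)$ groups. Within a group, $\lfloor\log H\rfloor$ is constant, while $\Psi(1)$ and $\Psi'(1)$ vary by at most $\eps|\Psi'(1)|$.

Take $\Psi_1,\Psi_2$ in one group, with $H_1\le H_2$. The map $\chi=\Psi_2^{-1}\circ\Psi_1$ is defined near $1$, and $\chi(1)$ and $\chi'(1)$ are $1+O(\eps)$. The polynomial $f^p$ in \eqref{EqODE} is the same for both charts, so $\chi'=(\xi_2/\xi_1)(1+O(\eps))$ wherever $\chi$ is defined. Therefore $\chi'=1+O(\eps)$. It follows that $\chi$ continues along $[1,H_1]$, with $|\chi(t)-t|<t/16$. So the windows $(\Psi_i(H_i),H_i|\Psi_i'(H_i)|)$ are $C$-close. Let $\mathcal L_I$ consist of one such window from each group.
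\end{proof}

\begin{Prop}\label{PropRed}
There are constants $\kappa_0,C_3$ and, for every $K\ge A^2$, a set $\mathcal L$ of at most $K^C$ windows of scale $\lesssim1$, with the following property. Let $x\in V_1$ be a Fatou point and $\omega(x)\le s\le\min(1,e^{A/2}\omega(x))$. Suppose that $\dist(x,\C\setminus V_i)\le e^{A/2}\omega(x)$, where $i\ge0$ and $\lambda(i)+C_3A^2\le K$. Then there is $t$ such that $f^t$ is univalent on $D(x,\kappa_0s)$, and one of the following holds:
\begin{itemize}
\item[$1)$] the image $(x_t,s_t)$ of $(x,s)$ is $2$-close to a window in $\mathcal L$, and $\dist(x_t,\C\setminus V_{i'})\lesssim s_t$ for some $i'\ge0$ with $\lambda(i')\le\lambda(i)+C_3A^2$;
\item[$2)$] $t=T(x)$.
\end{itemize}
\end{Prop}
\begin{proof}
If $x\notin V_{i+1}$, replace $i$ by the last index with $x\in V_{i+1}$. By Lemma~\ref{LmG}, Proposition~\ref{PropLevel} applies in either case. Let $j_*$ be the first index it covers. Choose $j\ge0$ with $x\in V_{j+1}$ and $r_j(x)\asymp s$, and follow the trajectory of $x$ from index $j$. Before time $T(x)$, its steps with index at least $j_*$ have total loss at most $\eps_0$. Stop as soon as one of the following happens:
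\begin{itemize}
\item[(a)] the time is $T(x)$;
\item[(b)] the index is $0$;
\item[(c)] the index is less than $j_*$ and the next pass is less than $R_0$;
\item[(d)] the loss has reached $1$.
\end{itemize}
Up to this moment the loss is at most $2$. So $f^t$ is univalent on $D(x,\kappa_0s)$, by Lemma~\ref{LmS}(a), and $(x_t,s_t)$ is $C$-close to $W_{j-t}(x_t)$.

Case (a) is $2)$; suppose it does not occur. In cases (b) and (c), the window is $K^C$-close to $(0,e^{-k})$ for an integer $0\le k\le K$. In case (d), a loss of at least $1/2$ is spread over $O(K)$ epochs, so one of them accounts for at least $K^{-2}$. Proposition~\ref{PropThin} applies to the steps in this epoch. Its last hypothesis holds because $T(x)$ has not been reached and $\omega(x_t)\gtrsim e^{-A/2}r_{j-t}(x_t)$.

In all three cases we get, at an index $i'=j-t<j_*$, a window $K^C$-close to one of $K^C$ fixed windows. Each such neighborhood is covered, up to $2$-closeness, by $K^C$ windows. Let $\mathcal L$ consist of those of scale $\lesssim1$.
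\end{proof}

\section{Along the boundary of a Siegel disk}\label{sec:siegel}
It remains to deal with case $2)$. Here the window may be crossed by exponentially many thin fingers of a Siegel disk, as in the perturbations studied by Buff and Ch\'eritat \cite{BC}. We no longer try to move it to a standard position. Instead we describe the picture in it directly.

Say that a circuit \emph{estimates the distance} on a set with error $\eps$ if it computes there a function $\tilde d$ with
\[
\tilde d/C-\eps\le\dist(\cdot,J)\le C\tilde d+\eps.
\]
Positions and lengths are given relative to the window under consideration. From now on $n$ is large, $A=n^3$, and ``polynomial'' means bounded by a fixed power of $n$.

\begin{Prop}\label{PropSiegel}
Let $x$ lie in a Siegel disk, at hyperbolic distance at least $1/2$ from its center, and let $e^{-n}s\le\omega(x)\le s$. Suppose that $f^p$ is univalent on $D(x,s)$, that $|x_p-x|\le2e^{-A}\omega(x)$, and that $|x_m-x|\ge e^{-A}\omega(x)$ for $0<m<p$. Then a circuit of polynomial size estimates the distance on $D(x,\kappa_1s)$ with error $e^{-n}s$, where $\kappa_1>0$ is a constant.
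\end{Prop}

Rescale so that $x=0$ and $s=1/\kappa_1$ is a large constant. We will estimate the distance on $\D$ with error $O(e^{-2n})$. Put
\[
g=f^p,\qquad X=g-\id,\qquad\vartheta=|X(0)|/\omega(0).
\]
On every Siegel disk, $g$ acts as the rotation by one and the same angle $\alpha$, and $|\alpha|\lesssim\vartheta$. Also $|X|\lesssim\vartheta\,\omega(0)$ on a disk of radius $\asymp\omega(0)$ about $0$. The Koebe theorem bounds $X$ on $D(0,s/2)$, so by the three circles theorem
\[
|X|\le\theta:=\vartheta^{1/(Cn)}\le e^{-n^2/C}\quad\text{on }D(0,s/4).
\]
In particular, $f^m$ is univalent on $D(0,s/5)$ for all $m\le p/\sqrt\theta$. We assume $\alpha>0$; otherwise replace the form $dz/X$ by $-dz/X$ below.

\subsection{Where $X$ varies slowly}
Call a point $y$ \emph{visible} if $\dist(y,J)\ge e^{-2n}$. Put $\delta=e^{3n}\theta$.

\begin{Lm}\label{LmPath}
Let $\gamma$ be a path which starts at a visible point $y_0\in D(0,s/4)$ and avoids the zeros of $X$. Integrating along $\gamma$, put $t(y)=\int_{y_0}^ydz/X$ and $\ell(y)=\int_{y_0}^y|dz/X|$. Suppose that $\Im t\ge\delta\ell$ all along $\gamma$. Then $\gamma$ lies in a Siegel disk, and its linearizing map $\phi$ onto $\D$ satisfies
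\[
\phi(y)=\phi(y_0)\,e^{i\alpha\tilde t(y)},\qquad|\tilde t-t|\le\delta\ell/2.
\]
\end{Lm}
\begin{proof}
The points $y_0$ and $g(y_0)$ lie in one Fatou component, at hyperbolic distance $\lesssim e^{2n}\theta$. So this component is a Siegel disk, and $\alpha/(1-|\phi(y_0)|)\lesssim e^{2n}\theta$. By the Koebe theorem, $X=i\alpha(\phi/\phi')(1+O(e^{2n}\theta))$ on a neighborhood of the compact set $\{|\phi|\le|\phi(y_0)|\}$. The formula therefore holds while $\gamma$ stays in this neighborhood. It gives $\Im\tilde t\ge0$, so $\gamma$ never leaves the compact set.
\end{proof}

Fix a large constant $N$. A holomorphic function $Y$ is \emph{flat} on a disk $Q$ if it stays within one percent of a nonzero constant on $NQ$. It is \emph{tame} on $Q$ if $\log(\sup_{2Q}|Y|/\sup_Q|Y|)$ is polynomial.

Suppose $Y$ is tame on a disk of radius $r\le1$. By Lemma~\ref{LmC}, this disk is covered by polynomially many disks of two kinds. Those of the first kind have radius $e^{-2n}r$ and are centered at zeros of $Y$. On those of the second kind $Y$ is flat; their radius is $\asymp\varrho/P$, where $P$ is as in that lemma and $\varrho$ is the smaller of $r$ and the distance to the zeros. On a disk of the first kind we estimate the distance by storing its value at the center. We do the same on any disk $Q$ such that $2Q$ misses $J$, and ignore such disks from now on.

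\begin{Lm}\label{LmTame}
If $X$ is tame on a disk of radius at most $1$ centered in $D(0,7)$, then a circuit of polynomial size estimates the distance on it.
\end{Lm}
\begin{proof}
It suffices to treat a disk $Q=D(q,r)$ on which $X$ is flat. If $Q$ has no visible point, output $0$. Otherwise let $\Theta$ be a primitive of $|X(q)|/X$; it is nearly an isometry. Let $y_0$ minimize $\Im\Theta$ among the visible points of $\overline{10Q}$, and output
\[
\tilde d(y)=\max(0,\Im\Theta(y)-\Im\Theta(y_0)).
\]
Apply Lemma~\ref{LmPath} to segments which are straight in the coordinate $\Theta$. It shows that all points of $3Q$ with $\Im\Theta\ge\Im\Theta(y_0)+C\delta r$ are Fatou points. This gives the lower bound for the distance. For the upper bound, move from $y$ in the direction of decreasing $\Im\Theta$. Either we reach an invisible point within distance $\lesssim\tilde d(y)+e^{-2n}$, or we leave $10Q$ first. In the latter case $\tilde d(y)\gtrsim r\gtrsim\dist(y,J)$.
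\end{proof}

\subsection{Where $X$ varies quickly, there is a symmetry}
We will choose polynomials $P_0,M,P_1,P_2,P_3$ in $n$, each much larger than the previous one. If $\vartheta\ge e^{-P_3}$, then $X$ is tame on $\D$ and we are done. So assume $\vartheta<e^{-P_3}$, and hence $\delta\le e^{-P_2}$.

Fix a small constant $\delta_0$. We say that $X$ has a \emph{stripe} of width $|u|$ centered at $y$ if
\[
\big|X(y+u\zeta)\,e^{-\zeta}/X(y)-1\big|\le\delta_0\quad\text{for }|\zeta|\le10M.
\]

\begin{Lm}\label{LmWV}
Let $Y\not\equiv0$ be holomorphic and $2\pi i$-periodic near the strip $\tau_0\le\Re t\le\tau_0+1$. Put $b(\tau)=\log\max_{\Re t=\tau}|Y|$, and suppose that its right derivative satisfies $b'(\tau_0)\ge M^4$. Then there are $t_*$ in the strip and $\nu\ge M^4$ such that $|Y(t_*+\zeta/\nu)e^{-\zeta}/Y(t_*)-1|\le\delta_0/2$ for $|\zeta|\le20M$.
\end{Lm}
\begin{proof}
The function $b$ is convex. Put $\eps=\delta_0/(CM)$ and $\tau_{i+1}=\tau_i+80M/b'(\tau_i)$. If $b'(\tau_{i+1})>(1+\eps)b'(\tau_i)$ for all $i$, then $b'$ becomes infinite before $\tau_0+1/2$, which is absurd. So at the first failure $\nu\le b'\le(1+\eps)\nu$ on $[\tau_i,\tau_{i+1}]$, where $\nu=b'(\tau_i)$. Let $t_*$ be a point of maximum modulus on the middle line. Then $Y(t_*+\zeta/\nu)e^{-\zeta}/Y(t_*)$ equals $1$ at $0$ and is bounded by $e^{40\eps M}$ for $|\zeta|\le40M$. Apply the Schwarz--Pick lemma.
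\end{proof}

Use this lemma with $t=\log(z-q)$, a change of variable which is nearly affine on the scale of a stripe. We obtain:
\begin{equation}\label{EqAlt}
\begin{gathered}
X\text{ is tame on }Q=D(q,r),\\
\text{or has a stripe of width at most }r/M^3\text{ centered in }6Q.
\end{gathered}
\end{equation}

\begin{Lm}\label{LmSym}
If $X$ has a stripe of width $u\le M^{-3}$ centered in $D(0,7)$, then there is an iterate $h=f^m$, $0<m<p$, such that $|h-\id|\lesssim M^{-1/4}$ on $D(0,10)$, and $|h(y)-y|\lesssim Mu$ at a point $y$ within $10Mu$ of the center of the stripe.
\end{Lm}
\begin{proof}
After a bounded shift of the coordinate $\zeta$ of the stripe, $g(\zeta)=\zeta+\kappa e^\zeta(1+O(\delta_0))$, where $0<\kappa\lesssim\theta$ by Cauchy's estimate. Thus $g$ changes $w=-e^{-\zeta}$ by $\kappa(1+O(\delta_0))$. For $0\le k<M$, the function $w$ maps the strip $|\Im\zeta-(2k+1)\pi|<\pi/2$ onto the right half-plane. Let $E_k$ be the part of this strip where $|w-1|<1/2$.

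We claim that $E_k$ cannot be pulled back univalently $\lfloor2/\kappa\rfloor$ times by $g$, along the branch close to the identity at the point $w=1+i/4$. The backward orbit of this point stays in a bounded region of the $\zeta$-plane, and the derivative along it is bounded. If the pullbacks existed, then by the Koebe theorem those of the segment $[1,1+i/4]$ would stay in a bounded region too, with a bound independent of $\delta_0$. As $g$ is injective there, they would follow the branch close to the identity. But along that branch the point $w=1$ reaches $|w|\lesssim\delta_0$, that is, $\Re\zeta\ge\log(1/\delta_0)-C$. For small $\delta_0$ this is a contradiction.

So one of the pullbacks contains a critical value $f^{m_k}(0)$ of $g$, where $1\le m_k\le p$. It follows that the point
\[
y_k=g^{\lceil2/\kappa\rceil}(f^{m_k}(0))
\]
lies in the $k$-th strip and has $|w|\asymp1$. These $M$ points are distinct, so the $m_k$ are distinct. The values $X(y_k)$ have comparable moduli. By the pigeonhole principle, $X(y_{k'})/X(y_k)=1+O(M^{-1/2})$ for some $k,k'$ with $m=m_{k'}-m_k>0$.

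Put $h=f^m$ and $y=y_k$. Then $h(y)=y_{k'}$, so $|h(y)-y|\lesssim Mu$. Since $h$ commutes with $g$, we have $h(g(y))-h(y)=X(h(y))$. By the Koebe theorem, $h'(y)=1+O(M^{-1/2})$ and $h''$ is bounded. Hence, for $i\le M_1=\lfloor M^{1/4}\rfloor$, the points $h^i(y)$ stay within $1/M$ of $y$, and $(h^i)'(y)=1+O(M^{-1/4})$.

All these $h^i$ are univalent on $D(0,s/5)$. Since $s$ is large, their average $\chi=M_1^{-1}\sum_{i<M_1}h^i$ satisfies $|\chi'-1|\le1/2$ on $D(0,100)$, and $h(D(0,10))\subset D(0,100)$. Finally, $\chi\circ h-\chi=(h^{M_1}-\id)/M_1=O(M^{-1/4})$ on $D(0,10)$.
\end{proof}

For every such $h$, the function $Y=h-\id$ has $|Y(0)|\ge e^{-A-n}$, by the hypothesis of Proposition~\ref{PropSiegel}. So Lemma~\ref{LmC} applies to it on $D(0,3)$, with a polynomial $P_0$ that does not depend on $M$.

\subsection{Proof of Proposition \ref{PropSiegel}}
\emph{Step 1: the finest symmetry.} By \eqref{EqAlt} and Lemma~\ref{LmTame}, we may assume that Lemma~\ref{LmSym} supplies some $h_1=\id+Y_1$. Cover $\D$ as above by polynomially many disks, according to the zeros of $Y_1$. It suffices to treat one disk $Q=D(q,r)$ on which $Y_1$ is flat. We have $r\ge e^{-3n}$. Since $|Y_1|$ and $|Y_1'|$ are $\lesssim M^{-1/4}$, the choice of radii gives $|Y_1|\lesssim P_0M^{-1/4}r$ on $NQ$.

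By \eqref{EqAlt} again, we may assume that there is a stripe of width $u\le r/M^3$ centered in $6Q$. Let $h=\id+Y$ be the iterate it supplies. Then $|Y|\lesssim M^{-1/4}r$ on $NQ$. Since $h$ and $h_1$ commute,
\[
Y(h_1(z))-Y(z)=Y_1(h(z))-Y_1(z)=O\big(|Y_1(q)|/(Nr)\big)\,Y(z)\quad\text{on }\tfrac N2Q.
\]
A zero of $Y$ in $\frac N4Q$ would thus produce more than $P_0$ zeros along its $h_1$-orbit. So there is none, and Lemma~\ref{LmC} gives $|(\log Y)''|\lesssim P_0/r^2$ on $\frac N8Q$. Taylor's formula and the last display now give
\[
r\,|(\log Y)'|\lesssim1/N+P_0^2M^{-1/4}.
\]
So $Y$ is within one percent of a constant on $100Q$. Its modulus $v=|Y(q)|$ satisfies $e^{-4nP_0}\le v\lesssim Mu$. In particular, the widths of the stripes centered in $6Q$ are bounded below. Choose $u$ within a factor of $2$ of their infimum.

\emph{Step 2: the cylinder.} The region between a diameter of $100Q$ orthogonal to $Y(q)$ and its image under $h$ is a fundamental domain for $h$. Glue its sides, uniformize the resulting annulus, and extend by the dynamics, as in the construction of Fatou coordinates. This gives a univalent $\Phi$ on $50Q$ with $\Phi\circ h=\Phi+1$ and $\Phi(q)=0$. By the Koebe theorem, $\Phi'Y=1+O(M^{-1/4})$ on $20Q$. Put $\zeta=\Phi(z)$ and $H=r/v$, and call $\Im\zeta$ the \emph{height}.

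In this coordinate $J$ is $1$-periodic. So is $\widetilde X=\Phi\circ g\circ\Phi^{-1}-\id$, and $d\zeta/\widetilde X=(1+O(\delta))\,dz/X$. The circuit computes $\zeta$ and subtracts an integer. As $2Q$ meets $J$, this changes the distance to $J$ by a bounded factor. So it suffices to treat $0\le\Re\zeta\le1$, $|\Im\zeta|\le2H$.

The logarithm of the maximum of $|\widetilde X|$ on a horizontal line has slope $\lesssim M^4$ at heights in $[-5H,5H]$. Otherwise Lemma~\ref{LmWV}, with $t=\pm2\pi i\zeta$, would give a stripe centered in $6Q$ of width $\lesssim v/M^4<u/2$. Hence $X$ is tame on disks of size $\asymp v$ about the points in question. By Lemma~\ref{LmTame}, we can therefore estimate the distance at all points whose height is within a polynomial of one of polynomially many \emph{special} heights.

By Lemma~\ref{LmC}, the winding numbers of $\widetilde X$ over one period at heights near $\pm4H$ are polynomial. Hence so are the number of its zeros per period between these heights, and all intermediate winding numbers. Let $P_1$ bound these numbers, and be so large that $v/P_1\ge e^{-P_1}$. Declare $\pm4H$ and the heights of the zeros special.

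Between two consecutive special heights, $\widetilde X=\exp(2\pi im\zeta+L(\zeta))$ with $|m|\le P_1$ and $L$ periodic. By Lemma~\ref{LmC}, $L'$ is polynomially bounded at distance at least $1$ from both heights. So its Fourier series gives
\begin{equation}\label{EqMono}
\widetilde X=a\,e^{2\pi im\zeta}\big(1+O(e^{-P_2})\big)
\end{equation}
at distance at least $P_2$ from them. It remains to treat each \emph{stretch}, by which we mean the part at distance at least $2P_2$ from both heights.

\emph{Step 3: a stretch with $m=0$.} The directions permitted by Lemma~\ref{LmPath} fill almost a half-circle. So they include one of the four sectors of directions making an angle between $1/10$ and $1/5$ with the vertical. Say it points upward. Let $y_*$ be the least height of a visible point of the stretch with $0\le\Re\zeta\le1$, and declare it special. Below $y_*$, or everywhere if there is no such point, output $0$.

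By Lemma~\ref{LmPath} the sector at this point consists of Fatou points, and its integer translates cover the stretch above height $y_*+C$. There the distance to $J$, measured in $\zeta$, is periodic, $1$-Lipschitz, and at least the distance to the ends of this range of heights. So it is comparable to a constant on each interval of a Whitney decomposition of the range. We store these $O(\log H)$ constants.

\emph{Step 4: a stretch with $m\ne0$.} Let $w=-e^{-2\pi im\zeta}/(2\pi ima)$, so that $dw=(1+O(e^{-P_2}))\,dz/X$. The vertical lines $\Im w=0$ cut the stretch into \emph{upper} bands, where $\Im w>0$, and \emph{lower} bands. There are $2|m|$ bands per period. Put $\eps=e^{-2n}$.

First, no point $w_0$ with $\Im w_0\le-\eps|w_0|$ is visible. Otherwise, move from $w_0$ radially to $\eps w_0/10$, and then once around $w=0$. This path stays in the region where \eqref{EqMono} holds, and Lemma~\ref{LmPath} applies to it. At the two ends of the circle, the values of $\tilde t$ differ by $O(e^{-P_2}|w_0|)$, while $\Im\tilde t\gtrsim\eps|w_0|$. The map $\tilde t\mapsto\phi^{-1}(\phi(y_0)e^{i\alpha\tilde t})$ sends the upper half-plane into the Siegel disk. So the two ends are at hyperbolic distance $O(e^{-P_2}/\eps)$. But their $\zeta$-coordinates differ by $\pm1/m$. Thus their Euclidean distance is $\gtrsim e^{-P_1}$, while $\omega\lesssim1$ at both. This is a contradiction. So in the lower bands we output $0$.

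Next, take an upper band. Among its visible points with $\Im w\ge\eps|w|$, let $w_0$ have the least modulus, and declare its height special. Where $|w|<|w_0|$, or everywhere in the band if there is no such point, output $0$.

If $|w|\ge|w_0|/\eps$ and $\Im w\ge3\eps|w|$, then Lemma~\ref{LmPath} applies to the segment $[w_0,w]$, so $w$ is a Fatou point. The two neighboring bands are lower ones. Hence, away from the special heights, the distance to $J$ in this part of the band is comparable to the distance to the sides of the band, up to an error $O(e^{-2n})$. This we compute from $\Re\zeta$.

There are polynomially many stretches, bands and special heights, and all stored numbers need only polynomially many digits. \qed

\section{Constructing the circuits}\label{sec:proof}
We first prove an auxiliary statement.

\begin{Prop}\label{PropEst}
For every $c\in\mathcal E$ and every large $n$, a circuit of size $n^C$ estimates the distance on $D(0,6)$ with error $O(e^{-n/2})$.
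\end{Prop}
\begin{proof}
Let $\mathcal L$ be the set from Proposition~\ref{PropRed}, with $K=(n+2)C_3A^2$. We define \emph{states} of depth $0,1,\dots,n$. Each is a window $(x',s')$. The only state of depth $0$ is $(0,2)$, and the other states belong to $\mathcal L$. A state of depth $k$ will satisfy $\dist(x',\C\setminus V_i)\lesssim s'$ for some $i\ge0$ with $\lambda(i)\le\lambda(0)+kC_3A^2$.

Fix a large constant $C_4$ and a small constant $\kappa$. Given a state, put $s=s'/C_4$ and cover $D(x',3s')$ by a bounded number of \emph{cells} $Q$ of radius $\kappa s$. To each cell we attach an instruction, valid on $2Q$.

If $4Q$ misses $J$, the instruction is to output the stored distance from the center of $Q$ to $J$. If $\omega<e^{-n/2}s$ on $2Q$, it is to output $0$. It is also to output $0$ in all remaining cells of depth $n$.

Otherwise choose $x\in2Q$ with $\omega(x)\ge e^{-n/2}s$; note that $\omega(x)\lesssim\kappa s$. If $x$ lies in a bounded Fatou component, move it by hyperbolic distance at most $1$, so that its orbit enters a Siegel disk at distance at least $1/2$ from the center. Apply Proposition~\ref{PropRed} to $(x,s)$. For small $\kappa$, the resulting iterate is univalent on a large multiple of $Q$.
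\begin{itemize}
\item In case $1)$, $f^t$ maps $2Q$ into $D(x'',3s'')$, where $(x'',s'')\in\mathcal L$. Make this window a state of the next depth. The instruction is to apply $f^t$ and pass to that state. In the coordinates normalized by the two windows, $f^t$ has derivative between $C_4/4$ and $4C_4$ on $2Q$.
\item In case $2)$, let $t-p$ be the earlier time in the definition of $T(x)$. Proposition~\ref{PropSiegel} applies at $x_{t-p}$, with radius $\kappa_0s|Df^{t-p}(x)|/4$. The instruction is to apply $f^{t-p}$ and run the circuit given by that proposition.
\end{itemize}
Only the normalized maps are stored, and all stored distances are measured in units of $s'$. So the lengths of the iterates and the actual sizes of the windows do not matter.

Given $z$, start at depth $0$ and follow the instructions. Let $F$ be the composition of the maps applied so far, and $s'$ the current scale. Keep track of $D=|F'(z)|/s'$, which starts at $1/2$ and at least doubles at each change of state. By \eqref{EqOmega},
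\[
\omega(z)=\frac{\omega(F(z))}{s'}\cdot\frac1D.
\]
If the run ends before depth $n$, it estimates $\omega(F(z))/s'$ with error $O(e^{-n/2})$, and we divide by $D$. After any change of state $\omega(F(z))\lesssim s'$, so only bounded values need be stored. If the run reaches depth $n$, then $\omega(z)\lesssim2^{-n}$, and either possible output is correct.

There are at most $n$ changes of state, and each multiplies numerical errors by a bounded factor. So Taylor polynomials of degree $O(n)$ with $O(n)$-digit coefficients keep the true point in the double of the chosen cell, and give $D$ to within a factor of $2$. The number of states is at most $n|\mathcal L|+1\le n^C$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ThMain}]
For $c\notin\mathcal E$ the set $J_c$ is poly-time computable with an oracle for $c$, by \cite{Br05,Ret,Br06}. Let $c\in\mathcal E$ and $\eps=2^{-n-2}$. Proposition~\ref{PropEst}, used with $O(n)$ in place of $n$, gives an estimate $\tilde d$ with some constant $C$ and error at most $\eps/(100C^2)$. Given $z$, evaluate $\tilde d$ on a grid of step $\eps/(100C^2)$ in $D(z,5\eps/4)$. Output $1$ if some value is at most $\eps/(10C)$, and $0$ otherwise. If $\dist(z,J)\le\eps$, there is such a value, and if $\dist(z,J)\ge2\eps$, there is none.
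\end{proof}

\begin{proof}[Proof of Corollary \ref{CoMain}]
A set in $\mathcal J$ is arbitrarily close to some $J_c$ with $c\in\mathcal E$, so the estimates of Proposition~\ref{PropEst} for that $c$ serve for it too. A circuit of size $Cn^C$ is specified by polynomially many bits, and determines the set to within $O(2^{-n})$. This gives the covering. Finally, if SAT were reducible in polynomial time to the pixel problem of some $J_c$, then it would have circuits of polynomial size. The polynomial hierarchy would then collapse, by \cite{KL}.
\end{proof}

\begin{thebibliography}{99}
\bibitem{BBY06} I. Binder, M. Braverman and M. Yampolsky, \emph{On computational complexity of Siegel Julia sets}, Comm. Math. Phys. 264 (2006), 317--334.
\bibitem{Br05} M. Braverman, \emph{Hyperbolic Julia sets are poly-time computable}, Electron. Notes Theor. Comput. Sci. 120 (2005), 17--30.
\bibitem{Br06} M. Braverman, \emph{Parabolic Julia sets are polynomial time computable}, Nonlinearity 19 (2006), 1383--1401.
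\bibitem{BY06} M. Braverman and M. Yampolsky, \emph{Non-computable Julia sets}, J. Amer. Math. Soc. 19 (2006), 551--578.
\bibitem{BC} X. Buff and A. Ch\'eritat, \emph{Quadratic Julia sets with positive area}, Ann. of Math. 176 (2012), 673--746.
\bibitem{DY16} A. Dudko and M. Yampolsky, \emph{Poly-time computability of the Feigenbaum Julia set}, arXiv:1404.1236.
\bibitem{DY18} A. Dudko and M. Yampolsky, \emph{Almost every real quadratic polynomial has a poly-time computable Julia set}, arXiv:1702.05768.
\bibitem{DY19} A. Dudko and M. Yampolsky, \emph{On computational complexity of Cremer Julia sets}, arXiv:1907.11047.
\bibitem{Hay} W. K. Hayman, \emph{The local growth of power series: a survey of the Wiman--Valiron method}, Canad. Math. Bull. 17 (1974), 317--358.
\bibitem{KL} R. Karp and R. Lipton, \emph{Some connections between nonuniform and uniform complexity classes}, Proc. 12th ACM STOC (1980), 302--309.
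\bibitem{Mil} J. Milnor, \emph{Dynamics in one complex variable}, 3rd ed., Princeton University Press, 2006.
\bibitem{Ret} R. Rettinger, \emph{A fast algorithm for Julia sets of hyperbolic rational functions}, Electron. Notes Theor. Comput. Sci. 120 (2005), 145--157.
\bibitem{RY} C. Rojas and M. Yampolsky, \emph{Real quadratic Julia sets can have arbitrarily high complexity}, arXiv:1904.06204.
\bibitem{Ye} Z. Ye, \emph{Hyperbolic area of Fatou components and new proofs of no-wandering-domain theorems}, arXiv:2609.23834.
\end{thebibliography}
\end{document}
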